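\documentclass[oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\mcZ}{\mathcal{Z}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
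\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{The Debarre--de Jong Conjecture in Characteristic $p>d(d-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Fano scheme of lines on every smooth hypersurface of degree $d\leq n$ in $\PP^n$ has the expected dimension $2n-d-3$ in characteristic $p>d(d-1)$. Our strategy is to construct, on each subvariety of the hypersurface, differential forms with few poles that survive iteration of the Cartier operator. Such forms bound every family of lines sweeping out the subvariety, whether or not the family is separable. The method applies to all smooth complete intersections in projective bundles. In the Fano range, it replaces genericity by smoothness in the dimension theorem of Ilten and Kelly for lines on complete intersections in nonsingular toric varieties.
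\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $X\subset\PP^n$ be a hypersurface of degree $d\geq 2$, with $n\geq 3$. Its Fano scheme of lines $\bF_1(X)$ is cut out of the Grassmannian by $d+1$ local equations, so one expects it to have dimension $2n-d-3$. When this number is non-negative, the expectation is correct for \emph{general} $X$, and there are analogous results for general complete intersections \cite{BV,DM}. Ilten and Kelly extended this theory to general complete intersections in toric varieties \cite{IK}.

It is much harder to control \emph{every} smooth $X$. The Debarre--de Jong conjecture \cite{Deb} predicts that $\dim\bF_1(X)=2n-d-3$ whenever $X$ is smooth and $d\leq n$, provided that the characteristic is zero or at least $d$. In characteristic zero, this was proved for $d\leq 8$ by Beheshti \cite{Beh06,Beh14}, for $n\geq 2d-4$ by Beheshti and Riedl \cite{BR}, and recently in full by Yu \cite{Yu}, building on \cite{LT}. Yu also proved the bound $\dim\bF_1(X)\leq n-3$ for $d\geq n$, proposed by Beheshti and Starr.

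Yu's proof needs the map from the universal line to the variety it sweeps out to be generically smooth. This can fail in characteristic $p$, and the dimension statement itself fails for Fermat hypersurfaces of degree $p+1\geq 4$. Spreading out Yu's theorem gives the conjecture for $p$ larger than an unspecified function of $d$. For explicit $p$, the quartic case goes back to Collino \cite{Col}. Starr, Tian and Zong showed that $X$ contains a free line if $p>d$ and $n>d$, and pointed out that this does not suffice for the conjecture \cite{STZ}. The circle method over function fields also yields dimension statements in positive characteristic, but for $n$ exponential or quadratic in $d$, see \cite{HL,Mis}.

\subsection{Summary of Results}
In this article, we prove the Debarre--de Jong conjecture and the Beheshti--Starr bound in characteristic $p>d(d-1)$. That is, for such $p$ and every smooth hypersurface $X\subset \PP^n$ of degree $d$,
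\[
\dim\bF_1(X)\leq\max\{2n-d-3,\ n-3\},
\]
see Corollary \ref{cor:hyp}. We also obtain most of the conjecture when $p$ is only a large multiple of $d$: it holds whenever
\[
p\geq 2d-1\qquad\text{and}\qquad n\geq d+\left\lfloor\frac{d(d-2)}{p-d}\right\rfloor.
\]
We do not settle the remaining cases with $d\leq p\leq d(d-1)$. Example \ref{ex:limit} shows that our method cannot reach all of them.

These are special cases of a bound for any smooth complete intersection $X$ in a $\PP^n$-bundle over a smooth variety (Theorem \ref{thm:main}). Suppose that $X$ has dimension $m$, and that its equations have degrees $d_1,\ldots,d_r$ along the fibers. If $p$ exceeds the dimension of the ambient bundle, then the lines of $X$ contained in fibers form a family of dimension at most
\[
\max\left\{\phi,\ m-2+\left\lfloor\frac{(m-1)\max_i d_i+\sum_i d_i}{p}\right\rfloor\right\},
\]
where $\phi$ is the expected dimension. In characteristic zero, the same holds without the floor term. In particular, the lines on a smooth Fano complete intersection in $\PP^n$ have the expected dimension once $p$ exceeds a bound quadratic in the degrees (Corollary \ref{cor:ci}). We deduce the analogous statement for the pieces $V_{\pi,1}$ of the Fano scheme of a toric complete intersection (Corollary \ref{cor:toric}), along with a bound for $k$-planes (Corollary \ref{cor:planes}).

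We never show that a family of lines is separable. Instead, we say that a variety $Y$ has \emph{stable forms of level $T$} if there are top-degree forms on $Y$, twisted by $\CO(p^\nu T)$, which survive $\nu$ applications of the Cartier operator for arbitrarily large $\nu$. The proof then has two parts:
\begin{itemize}
\item if $Y$ has stable forms of level $T$, then any family of lines sweeping out $Y$ has dimension at most $\dim Y+T-3$ (Theorem \ref{thm:lines});
\item every subvariety $Y$ of a smooth complete intersection has stable forms of an explicit small level, independent of the degree and singularities of $Y$ (Theorem \ref{thm:forms}).
\end{itemize}

\begin{ex}[See Example \ref{ex:fermat} for details]
Let $X\subset\PP^n$ be the Fermat hypersurface of degree $d\geq n$. It contains an $(n-3)$-dimensional family of lines, so our bound is attained when $p>d(d-1)$. If instead $d=p+1$ and $p>n$, then $X$ contains a family of lines of dimension at least $2n-6$, while our bound is $2n-4$. The floor term above is therefore necessary, and in this case it is correct to within $2$.
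\end{ex}

\subsection{Organization and Attribution}
In \S\ref{sec:prelim} we set up notation and define stable forms. These are a variant of the Frobenius-stable sections of \cite{Sch,BST}; a related use of Frobenius to rule out uniruledness appears in \cite{Pat}. In \S\ref{sec:lines} we show that stable forms bound families of lines.

The central construction is in \S\ref{sec:forms}, where we produce stable forms on arbitrary subvarieties. When the subvariety is the hypersurface itself, the result goes back to work of Fedder--Watanabe and Hara \cite{FW,Hara}. An effective version is \cite[Theorem 3.5]{BS}, and \cite[Remark 3.6]{BS} explains how to derive it from the theorem of Deligne and Illusie \cite{DI}. We use that theorem in the same spirit. To treat all subvarieties at once, we apply it to a vector bundle surjecting onto $\Omega_X^{\dim Y}$.

In \S\ref{sec:dim} we combine the two parts, and specialize to projective space and to toric varieties. Our proofs do not use the results of \cite{Yu}.

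\section{Preliminaries and Stable Forms}\label{sec:prelim}
\subsection{Families of Lines}
Throughout, $\KK$ is an algebraically closed field. Until \S\ref{sec:dim} it has characteristic $p>0$, unless we say otherwise. Varieties are integral and subvarieties are closed. We write $F$ for the absolute Frobenius morphism.

Let $Z=\spec A$ be an affine variety, and let $x_0,\ldots,x_n$ be homogeneous coordinates on $\PP^n$. A \emph{family of lines} in $Z\times\PP^n$ is a subvariety $B\subset Z\times\Gr(2,n+1)$. Its universal line $U\to B$ has a proper morphism to $Z\times\PP^n$. We say that $B$ \emph{sweeps out} the image $Y$ of this morphism. Every fiber of $U\to Y$ has dimension at least $\dim B+1-\dim Y$, and is a closed subset of the space $\PP^{n-1}$ of lines through a point. In particular:
\begin{equation}\label{eqn:hyperplane}
\begin{array}{l}
\text{If $\dim B\geq\dim Y$ and $H\subset \PP^n$ is a hyperplane, then every}\\
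\text{point of $Y\cap (Z\times H)$ lies on a line of $B$ contained in $Z\times H$.}
\end{array}
\end{equation}

\subsection{The Cartier Operator}
On a smooth variety, the Cartier operator $C$ maps closed $s$-forms to $s$-forms. It induces an isomorphism from the $s$th cohomology sheaf of $F_*\Omega^\bullet$ to $\Omega^s$, and it commutes with pullback along morphisms of smooth varieties \cite[\S7]{Katz}.

Let $K$ be the function field of a variety of dimension $y$, and set $\omega_K=\Omega^y_{K/\KK}$. All elements of $\omega_K$ are closed, so $C$ may be iterated on $\omega_K$. Let $z_1,\ldots,z_y$ be a $p$-basis of $K$, or equivalently a separating transcendence basis, and write $\dlog z=\bigwedge_i dz_i/z_i$. For $q=p^\nu$, the additive map $C^\nu$ is determined by
\begin{equation}\label{eqn:cartier}
C^\nu(g^qz^\alpha\dlog z)=\begin{cases} gz^{\alpha/q}\dlog z&\alpha\in q\ZZ^y,\\ 0&\text{else}\end{cases}
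\end{equation}
for $g\in K$ and $\alpha\in\ZZ^y$. It follows that on a purely transcendental extension $K(u_1,\ldots,u_s)$, we have for $\eta\in\omega_K$ that
\begin{equation}\label{eqn:product}
C^\nu(u^\beta\,\eta\wedge\dlog u)=\begin{cases} u^{\beta/q}\,C^\nu(\eta)\wedge\dlog u&\beta\in q\ZZ^s,\\ 0&\text{else}.\end{cases}
\end{equation}

Top-degree forms pull back to zero under inseparable maps, so we will push them forward instead. The following is a standard consequence of duality, see e.g.~\cite[\S2]{BST}. We include a direct proof.

\begin{lemma}\label{lemma:trace}
For any finite extension $K'$ of $K$, there is a surjective $K$-linear map $\Tr:\omega_{K'}\to\omega_K$ commuting with $C$.
\end{lemma}
\begin{proof}
It suffices to treat separable extensions and purely inseparable extensions of degree $p$. In the separable case $\omega_{K'}=K'\otimes_K\omega_K$, and we use the field trace $\tr$. The group $\omega_{K'}$ is generated by the forms $g^p\eta$ with $g\in K'$ and $\eta\in\omega_K$. Since $\tr(g^p)=\tr(g)^p$, both $C\circ \Tr$ and $\Tr\circ\, C$ send $g^p\eta$ to $\tr(g)C(\eta)$.

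In the inseparable case, write $K'=K(w)$, and extend $z_1=w^p$ to a $p$-basis $z_1,\ldots,z_y$ of $K$. Then $z'=(w,z_2,\ldots,z_y)$ is a $p$-basis of $K'$. For $g\in K$, define $\Tr(g\dlog z')=g\dlog z$ and $\Tr(gw^i\dlog z')=0$ for $0<i<p$. The group $\omega_{K'}$ is generated by the forms $g^p(z')^\alpha\dlog z'$ with $g\in K$. Both compositions send such a form to
\[
g\,z_1^{\alpha_1/p^2}z_2^{\alpha_2/p}\cdots z_y^{\alpha_y/p}\dlog z
\]
if all these exponents are integers, and to zero otherwise.
\end{proof}

\subsection{Stable Forms}
For a variety $Y$ of dimension $y$ with function field $K$, let $\mcK_Y$ be the image of $\Omega^y_{Y/\KK}$ in the constant sheaf $\omega_K$. This is a coherent torsion-free sheaf of rank one. Suppose now that $Y\subset Z\times\PP^n$. Since $C^\nu(g^q\eta)=gC^\nu(\eta)$, the operator $C^\nu$ takes rational sections of $\mcK_Y(qT)$ to rational sections of $\mcK_Y(T)$.

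\begin{defn}\label{defn:stable}
Let $T\geq 1$ be an integer. We say that $Y$ has \emph{stable forms of level $T$} if for infinitely many $\nu$, there exists $\eta\in H^0(Y,\mcK_Y(p^\nu T))$ with $C^\nu(\eta)\neq 0$.
\end{defn}

Multiplying $\eta$ by the $p^\nu$th power of a coordinate that is non-zero on $Y$, we see that stable forms of level $T$ give stable forms of every higher level.

\begin{ex}[Linear spaces]\label{ex:linear}
Let $Y=\PP^y$, with affine coordinates $z_1,\ldots,z_y$. The sections of $\mcK_Y(qT)$ are the forms $g\,dz_1\wedge\cdots\wedge dz_y$ with $\deg g\leq qT-y-1$. By \eqref{eqn:cartier}, the smallest monomial $g$ for which this survives $C^\nu$ is $(z_1\cdots z_y)^{q-1}$. Hence $\PP^y$ has stable forms of level $T$ exactly when $T\geq y+1$.
\end{ex}

In Definition \ref{defn:stable} we may replace $\mcK_Y$ by any smaller non-zero coherent sheaf. This is a version of the fact that the Jacobian ideal consists of test elements, see \cite[\S3]{HH}.

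\begin{lemma}\label{lemma:shrink}
Assume that $Y$ has stable forms of level $T$, and let $\M\subset\omega_K$ be a non-zero coherent sheaf on $Y$. Then for infinitely many $\nu$, there exists $\eta\in H^0(Y,\M(p^\nu T))$ with $C^\nu(\eta)\neq 0$.
\end{lemma}
\begin{proof}
We claim that for all $\mu\gg0$, the image of the $\CO_Y$-linear map $C^\mu:F^\mu_*\M\to\omega_K$ contains $\mcK_Y$. We may check this on an open affine $\spec R\subset Y$. Choose $0\neq c\in R$ with $c\,\mcK_Y\subset\M$ there. The module $\mcK_Y$ is generated by finitely many non-zero forms $dz=dz_1\wedge\cdots\wedge dz_y$ with $z_i\in R$. For each of them, $z_1,\ldots,z_y$ is a $p$-basis of $K$. Since $c$ is algebraic over $\KK(z)$, the ideal $cR$ contains a non-zero polynomial $g\in\KK[z]$. After scaling, some monomial $z^\alpha$ occurs in $g$ with coefficient one. If $q=p^\mu>\deg g$, then \eqref{eqn:cartier} gives
\[
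C^\mu\left((z_1\cdots z_y)^{q-1}z^{-\alpha}g\,dz\right)=dz.
\]
The form in parentheses lies in $\M$, which proves the claim.

Fix such a $\mu$, and let $\N\subset F_*^\mu\M$ be the preimage of $\mcK_Y$. Then $\N\to\mcK_Y$ is a surjection of coherent sheaves. By Serre vanishing, for $\nu\gg0$ every section of $\mcK_Y(p^\nu T)$ lifts to
\[
H^0(Y,\N(p^\nu T))\subset H^0(Y,\M(p^{\nu+\mu}T)).
\]
If the section survives $C^\nu$, its lift survives $C^{\nu+\mu}$.
\end{proof}

\section{Bounding Families of Lines}\label{sec:lines}
In characteristic zero, a section of $\omega(T)$ on a resolution of $Y$ bounds the anticanonical degree of a line moving in $Y$. Since such a line is free, this bounds the dimension of its family. The goal of this section is to obtain the same bound without freeness.

\begin{thm}\label{thm:lines}
Assume that $p>n$, and let $B$ be a family of lines sweeping out $Y\subset Z\times\PP^n$. If $Y$ has stable forms of level $T$, then
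\[
\dim B\leq\dim Y+T-3.
\]
\end{thm}

By Example \ref{ex:linear}, equality holds for the family of all lines in a linear space. We prove the theorem by induction, using the two lemmas below.

\subsection{Generically Finite Families}
\begin{lemma}\label{lemma:base}
If $Y$ is swept out by a family of lines $B$ with $\dim B=\dim Y-1$, then $Y$ does not have stable forms of level $1$.
\end{lemma}
\begin{proof}
Suppose that it does. The morphism $g:U\to Y$ from the universal line is proper and generically finite. Thus $g_*\mcK_U$ is coherent, with generic stalk $\omega_{\KK(U)}$. With $\Tr$ as in Lemma \ref{lemma:trace}, the sheaf $\M=\Tr(g_*\mcK_U)$ is coherent and non-zero. For $q=p^\nu$ large, every section of $\M(q)$ lifts to $(g_*\mcK_U)(q)$ by Serre vanishing. By Lemma \ref{lemma:shrink}, we may therefore find $\nu$ and
\[
\psi\in H^0(U,\mcK_U\otimes g^*\CO(q))
\]
with $\Tr(C^\nu\psi)=C^\nu(\Tr\psi)\neq0$. In particular, $C^\nu\psi\neq 0$.

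On the other hand, over a small smooth open subset $B^\circ\subset B$, we may identify $U$ with $B^\circ\times\PP^1$ and $g^*\CO(1)$ with $\CO_{\PP^1}(1)$. If $u$ is an affine coordinate on $\PP^1$, then
\[
\psi=\sum_{i=1}^{q-1}u^i\,\psi_i\wedge\frac{du}{u},\qquad \psi_i\in\omega_{\KK(B)}.
\]
No exponent $i$ is divisible by $q$, so $C^\nu\psi=0$ by \eqref{eqn:product}. This is a contradiction.
\end{proof}

\subsection{The Universal Hyperplane Section}
Given $Y\subset Z\times\PP^n$, set
\[
Y'=\Big\{(z,x,u)\in Y\times\bA^{n+1}\ \Big|\ \sum_{i=0}^n u_ix_i=0\Big\}\subset(Z\times\bA^{n+1})\times\PP^n.
\]
The projection $h:Y'\to Y$ is a vector bundle of rank $n$, namely the kernel of $\CO_Y^{n+1}\to\CO_Y(1)$. Its relative canonical bundle is $\CO(1)$, so
\begin{equation}\label{eqn:adj}
\mcK_{Y'}\cong (h^*\mcK_Y)(1).
\end{equation}
We order the coordinates so that $x_0$ is non-zero on $Y$. On the chart $x_0=1$, we have $u_0=-\sum_{i\geq1}u_ix_i$, and \eqref{eqn:adj} identifies a form $\psi$ on $Y$ with $\psi\wedge du_1\wedge\cdots\wedge du_n$.

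\begin{lemma}\label{lemma:step}
Assume that $p>n$ and $T\geq2$. If $Y$ has stable forms of level $T$, then $Y'$ has stable forms of level $T-1$.
\end{lemma}
\begin{proof}
The module $\bigoplus_{j\geq0}H^0(Y,\mcK_Y(j))$ is generated over $A[x_0,\ldots,x_n]$ in degrees at most some $\kappa$. Consider $q=p^\nu$ with $\nu\geq 1$ and $q/p\geq\kappa$, and $\eta\in H^0(Y,\mcK_Y(qT))$ with $C^\nu\eta\neq0$. Since $C^\nu$ is additive, we may assume that $\eta=x^\gamma\eta_0$, where $\eta_0$ is a section of degree at most $\kappa$ and $x^\gamma$ is a monomial. Then $\deg x^\gamma\geq2q-\kappa$.

We first extract a convenient factor of degree $q-1$ from $x^\gamma$. For each $i=0,\ldots,\nu-1$, we remove $p-1$ factors one at a time, each being the $p^i$th power of some variable. This is always possible. Indeed, when we are about to remove a factor of degree $p^i$, we have removed degree at most $q-1-p^i$. The remaining monomial thus has degree greater than
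\[
q-\kappa+p^i\geq(p-1)q/p+p^i\geq(n+1)p^i,
\]
so one of its $n+1$ exponents is at least $p^i$.

Let $x^\alpha$ be the product of the removed factors. By construction, $\alpha_0+\cdots+\alpha_n=q-1$, and there are no carries when this sum is computed in base $p$. By Lucas' theorem, the multinomial coefficient
\[
c=\frac{(\alpha_1+\cdots+\alpha_n)!}{\alpha_1!\cdots\alpha_n!}
\]
is prime to $p$.

The form $\psi=x^{\gamma-\alpha}\eta_0$ is a section of $\mcK_Y(q(T-1)+1)$. By \eqref{eqn:adj},
\[
\eta'=\Big(\prod_{i=0}^nu_i^{q-1-\alpha_i}\Big)\,\psi\wedge du_1\wedge\cdots\wedge du_n
\]
is a global section of $\mcK_{Y'}(q(T-1))$. We compute $C^\nu\eta'$ on the chart $x_0=1$ by expanding
\[
u_0^{q-1-\alpha_0}=\Big(-\sum_{i=1}^nu_ix_i\Big)^{\alpha_1+\cdots+\alpha_n}.
\]
This writes $\eta'$ as an integer combination of the forms
\[
\Big(\prod_{i=1}^n u_i^{q-\alpha_i+\beta_i}x_i^{\beta_i}\Big)\,\psi\wedge\dlog u,\qquad \beta_i\geq 0,\quad \sum_{i=1}^n\beta_i=\sum_{i=1}^n\alpha_i.
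\]
The exponents of $u_1,\ldots,u_n$ are positive and sum to $nq$. They are all divisible by $q$ only if $\beta_i=\alpha_i$ for every $i\geq 1$. Hence \eqref{eqn:product} gives
\[
C^\nu\eta'=\pm c\,C^\nu(\eta)\wedge du_1\wedge\cdots\wedge du_n\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
Set $a=\dim B+1-\dim Y\geq0$. We must show that $T\geq a+2$, so it suffices to show that $Y$ does not have stable forms of level $a+1$. We induct on $a$, allowing $Z$ to vary. The case $a=0$ is Lemma \ref{lemma:base}.

For $a\geq1$, let $B'\subset B\times\bA^{n+1}$ consist of the pairs $(L,u)$ such that $\sum u_ix_i$ vanishes on the line $L$. This is a vector bundle of rank $n-1$ over $B$. It is a family of lines in $(Z\times\bA^{n+1})\times\PP^n$, and by \eqref{eqn:hyperplane} it sweeps out $Y'$. We have $\dim B'+1-\dim Y'=a-1$, so by induction $Y'$ does not have stable forms of level $a$. The claim now follows from Lemma \ref{lemma:step}.
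\end{proof}

\section{Existence of Stable Forms}\label{sec:forms}
\subsection{The Non-Vanishing Theorem}\label{sec:setup}
From now on, we assume that $Z=\spec A$ is smooth of dimension $b$ with trivial tangent bundle. Set $P=Z\times\PP^n$ and $S=A[x_0,\ldots,x_n]$, graded so that $A$ has degree zero. We consider $X\subset P$ satisfying:
\begin{equation*}\label{eqn:dagger}
\begin{array}{l}
\text{$X$ is cut out by $r\geq1$ homogeneous elements $f_1,\ldots,f_r\in S$,}\\
\text{and is smooth over $\KK$ of pure dimension $m=b+n-r\geq1$.}
\end{array}\tag{$\dagger$}
\end{equation*}
We do not require $X\to Z$ to be smooth, or even flat. Writing $d_i=\deg f_i\geq0$, we set
\[
d=\sum_i d_i,\qquad \delta=\max_i d_i,\qquad\iota=n+1-d,\qquad\rho=(m-1)\delta+d.
\]
By adjunction, $\Omega^m_X\cong\CO_X(-\iota)$. For integers $t\geq 1$ and $0\leq e\leq m$, define
\[
T(t,e)=\begin{cases}\max\{t+e,\ \iota-e\}&\text{if $Z$ is a point},\\ \max\{t+e,\ \iota\}&\text{else}.\end{cases}
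\]

\begin{thm}\label{thm:forms}
Let $X$ satisfy \eqref{eqn:dagger}. Assume that $p>m$, and let $t\geq 1$ be an integer with $pt>\rho$. Then every subvariety $Y\subset X$ of codimension $e$ has stable forms of level $T(t,e)$.
\end{thm}

The proof requires a vanishing statement and a resolution. Both concern only $X$.

\subsection{Differential Forms on $X$}
Let $\E_X=\bigoplus_i\CO_X(d_i)$ be the normal bundle of $X$ in $P$.

\begin{lemma}\label{lemma:vanish}
We have $H^i(X,\Omega^s_X(j))=0$ for all $i\geq1$, $s\leq m-1$, and $j>\rho$.
\end{lemma}
\begin{proof}
If a sheaf has a finite left resolution by sheaves with no higher cohomology, then it has no higher cohomology itself. Each $\Omega^s_P$ is a direct sum of pullbacks of bundles $\Omega^{s'}_{\PP^n}$. By Bott's formula, which holds in every characteristic, $\Omega_P^s(j)$ has no higher cohomology for $j>0$. Using the Koszul resolution of $\CO_X$, the same is true of $\Omega^s_P|_X(j)$ for $j>d$.

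The conormal sequence gives a left resolution of $\Omega^s_X$ with terms
\[
\Omega_P^{s-h}|_X\otimes(\Sym^h\E_X)^*,\qquad 0\leq h\leq s.
\]
Each is a direct sum of bundles $\Omega^{s-h}_P|_X(-c)$ with $c\leq s\delta$. Hence $\Omega_X^s(j)$ has no higher cohomology for $j>s\delta+d$.
\end{proof}

The bundle $\Omega_X^{m-e}$ need not have any sections after twisting by $T(t,e)$. The next proposition, valid in any characteristic, is our substitute for such sections.

\begin{prop}\label{prop:G}
Let $t\geq1$ and $0\leq e\leq m$. There are a surjection $\G\to\Omega_X^{m-e}$ and an exact sequence
\[
0\to\G\to\mcL^0\to\mcL^1\to\cdots\to\mcL^e\to0
\]
in which each $\mcL^i$ is a finite direct sum of line bundles $\CO_X(-j)$ with $t\leq j\leq T(t,e)$.
\end{prop}
\begin{proof}
Set $\V=\CO_X(1)^{n+1}\oplus\CO_X^b$. By the Euler sequence, $T_P|_X=\V/\CO_X$. Differentiating the $f_i$ with respect to $x_0,\ldots,x_n$ and a basis of derivations of $A$ gives the Jacobian map $\V\to\E_X$. It is surjective since $X$ is smooth, and its kernel $\W$ surjects onto $T_X$. Hence there is a surjection
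\begin{equation}\label{eqn:surj}
\textstyle(\bigwedge^e\W)(-\iota)\to(\bigwedge^eT_X)(-\iota)\cong\Omega_X^{m-e}.
\end{equation}
The Koszul complex of $\V\to\E_X$ gives an exact sequence
\begin{equation}\label{eqn:koszul}
\textstyle0\to\bigwedge^e\W\to\bigwedge^e\V\to\bigwedge^{e-1}\V\otimes\E_X\to\cdots\to\Sym^e\E_X\to0.
\end{equation}

The Jacobian matrix has entries in $S$. It therefore defines a Koszul complex $M^\bullet$ of graded free $S$-modules, with terms
\[
\textstyle M^i=\bigwedge^{e-i}\big(S(1)^{n+1}\oplus S^b\big)\otimes\Sym^i\big(\bigoplus_lS(d_l)\big)\otimes S(-\iota),\qquad 0\leq i\leq e.
\]
By \eqref{eqn:koszul}, the associated complex of bundles on $X$ has $(\bigwedge^e\W)(-\iota)$ as its only cohomology sheaf, in degree zero. Every summand $S(-j)$ of $M^i$ has $j\leq\iota$. If $Z$ is a point, then $b=0$ and all $d_l\geq1$, so $j\leq\iota-e$. In both cases, $j\leq T(t,e)$.

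Now pass to the subcomplex $M^\bullet_{\geq t}$ of elements of internal degree at least $t$. This does not change the associated sheaves. If $j\geq t$, then $S(-j)_{\geq t}=S(-j)$ is free. If $j<t$, then $S(-j)_{\geq t}$ is a twist of the ideal $(x_0,\ldots,x_n)^{t-j}$. Powers of this ideal have linear resolutions, so $S(-j)_{\geq t}$ has a finite free resolution whose $h$th term is a sum of copies of $S(-t-h)$. Summing these, we get a resolution $R^i_\bullet$ of each $M^i_{\geq t}$.

Taking iterated mapping cones, we obtain a bounded complex $L^\bullet$ of graded free modules and a quasi-isomorphism $L^\bullet\to M^\bullet_{\geq t}$, where
\[
L^i=\bigoplus_{h\geq0}R_h^{i+h}.
\]
Here $L^i=0$ for $i>e$, and for $i\geq0$ only terms with $h\leq e$ occur. Thus for $i\geq 0$, every summand $S(-j)$ of $L^i$ satisfies $t\leq j\leq T(t,e)$.

Let $\mcL^\bullet$ be the complex of bundles on $X$ associated to $L^\bullet$. A quasi-isomorphism between bounded complexes of vector bundles on $P$ remains one after restriction to $X$. So $\mcL^\bullet$ is exact in positive degrees, and $\G=\ker(\mcL^0\to\mcL^1)$ surjects onto $(\bigwedge^e\W)(-\iota)$. We conclude by composing with \eqref{eqn:surj}.
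\end{proof}

\begin{cor}\label{cor:ext}
Let $\M$ be a coherent sheaf on $X$ with $H^i(X,\M(j))=0$ for all $i\geq1$ and $j\geq t$. Then $\Ext^i(\G,\M)=0$ for all $i\geq1$, and every morphism $\G\to\M$ extends to $\mcL^0$.
\end{cor}
\begin{proof}
For $h\geq 0$, set $\G^h=\ker(\mcL^h\to\mcL^{h+1})$, so that $\G^0=\G$ and $\G^{e+1}=0$. By hypothesis, $\Ext^i(\mcL^h,\M)=0$ for $i\geq1$. Descending induction using
\[
0\to\G^h\to\mcL^h\to\G^{h+1}\to0
\]
shows that $\Ext^i(\G^h,\M)=0$ for all $i\geq1$ and $h\geq 0$. The cases $h=0$ and $h=1$ give the two claims.
\end{proof}

\subsection{Lifting Through the Cartier Operator}
We use the following theorem of Deligne and Illusie.

\begin{thm}[{\cite[Th\'eor\`eme 2.1]{DI}}]\label{thm:DI}
Let $X$ be a smooth $\KK$-scheme of dimension less than $p$ which lifts to a smooth scheme over the Witt vectors $W_2(\KK)$. Then there is an isomorphism $\bigoplus_s\Omega_X^s[-s]\to F_*\Omega_X^\bullet$ in the derived category of $\CO_X$-modules which induces $C^{-1}$ on cohomology sheaves.
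\end{thm}

Any $X$ satisfying \eqref{eqn:dagger} admits such a lift. Indeed, the smooth affine variety $Z$ lifts, and arbitrary homogeneous lifts of the $f_i$ define a smooth scheme by the Jacobian criterion.

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Set $y=m-e$ and $K=\KK(Y)$, and let $\lambda_0:\G\to\Omega^y_X$ be the surjection of Proposition \ref{prop:G}. We will construct $\CO_X$-linear maps
\[
\lambda_\nu:\G\to F^\nu_*\Omega_X^y
\]
such that $\lambda_{\nu+1}$ takes values in closed forms and $C\circ\lambda_{\nu+1}=\lambda_\nu$.

Let $\mcZ\subset F_*\Omega_X^y$ be the sheaf of closed forms, and consider the complexes
\begin{align*}
\mcD&=[F_*\CO_X\to\cdots\to F_*\Omega_X^{y-1}\to\mcZ],\\
\mcD'&=[F_*\CO_X\to\cdots\to F_*\Omega_X^{y-1}],
\end{align*}
both starting in degree zero. They fit into an exact sequence
\begin{equation}\label{eqn:trunc}
0\to\mcZ[-y]\to\mcD\to\mcD'\to0.
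\end{equation}
Since $\mcD$ is the canonical truncation of $F_*\Omega_X^\bullet$ in degree $y$, Theorem \ref{thm:DI} provides a morphism $\sigma:\Omega_X^y[-y]\to\mcD$ in the derived category inducing $C^{-1}$ in degree $y$.

Suppose that $\lambda_\nu$ has been constructed. The functor $F_*^\nu$ is exact, so we may form
\[
\theta=F_*^\nu\sigma\circ\lambda_\nu[-y]:\ \G[-y]\to F_*^\nu\mcD.
\]
The composition of $\theta$ with $F_*^\nu\mcD\to F_*^\nu\mcD'$ is an element of $\Ext^y(\G,F_*^\nu\mcD')$. This group is filtered by subquotients of the groups
\begin{equation}\label{eqn:obs}
\Ext^{y-s}(\G,F_*^{\nu+1}\Omega_X^s),\qquad0\leq s\leq y-1.
\end{equation}
For $j\geq t$ we have $p^{\nu+1}j\geq pt>\rho$. By the projection formula and Lemma \ref{lemma:vanish},
\[
H^i\big(X,(F_*^{\nu+1}\Omega^s_X)(j)\big)=H^i\big(X,\Omega_X^s(p^{\nu+1}j)\big)=0
\]
for $i\geq1$. The groups \eqref{eqn:obs} thus vanish by Corollary \ref{cor:ext}. By \eqref{eqn:trunc}, $\theta$ factors through $F_*^\nu\mcZ[-y]$. Such a factorization is a morphism of sheaves $\lambda_{\nu+1}:\G\to F_*^\nu\mcZ$. Taking cohomology sheaves in degree $y$ shows that $C\circ\lambda_{\nu+1}=\lambda_\nu$, as desired.

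We now bring in $Y$. Let $\epsilon_\nu:F_*^\nu\Omega_X^y\to\omega_K$ be the $\CO_X$-linear map which restricts a form to $Y$ and then applies $C^\nu$. The Cartier operator commutes with restriction to the smooth locus of $Y$, so
\[
\epsilon_\nu\circ\lambda_\nu=\epsilon_0\circ\lambda_0
\]
for all $\nu$. This map is non-zero, since $\lambda_0$ is surjective and $\epsilon_0$ has image $\mcK_Y$.

For $\nu\gg0$, the sheaf $F_*^\nu\Omega_X^y$ satisfies the hypothesis of Corollary \ref{cor:ext} by Serre vanishing. Hence $\lambda_\nu$ extends to $\mcL^0$. The composition of this extension with $\epsilon_\nu$ is non-zero on some summand $\CO_X(-j)$ of $\mcL^0$, where $j\leq T(t,e)$. The map $\CO_X(-j)\to F_*^\nu\Omega_X^y$ is a section
\[
\eta\in H^0(X,\Omega^y_X(p^\nu j))\qquad\text{with}\qquad C^\nu(\eta|_Y)\neq0.
\]
Multiplying $\eta|_Y$ by $x_i^{p^\nu(T(t,e)-j)}$ for a coordinate $x_i$ that is non-zero on $Y$, we obtain the form required by Definition \ref{defn:stable}.
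\end{proof}

\begin{rem}
There is a counterpart of Theorem \ref{thm:forms} in characteristic zero: if $g:\widetilde Y\to Y$ is a resolution of singularities, then
\[
H^0\big(\widetilde Y,\omega_{\widetilde Y}\otimes g^*\CO(T(1,e))\big)\neq0.
\]
Indeed, $g_*\omega_{\widetilde Y}$ satisfies the hypothesis of Corollary \ref{cor:ext} with $t=1$, by the Grauert--Riemenschneider and Kawamata--Viehweg vanishing theorems. The non-zero map $\G\to\Omega_X^{m-e}\to g_*\omega_{\widetilde Y}$ therefore extends to $\mcL^0$.
\end{rem}

\begin{ex}[The limit of the method]\label{ex:limit}
Let $d=n$, and let $X\subset\PP^n$ be the Fermat hypersurface cut out by $f=\sum x_i^d$. By Theorem \ref{thm:forms}, $X$ has stable forms of level $1$ if $p>d(d-1)$. Suppose instead that $p=cd-1$ with $c\leq d-2$. Sections of $\omega_X(p)$ are given by polynomials $g$ of degree $p-1$. The map
\[
C:H^0(X,\omega_X(p))\to H^0(X,\omega_X(1))=\KK
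\]
sends $g$ to the $p$th root of the coefficient of $(x_0\cdots x_n)^{p-1}$ in $f^{p-1}g$. Since $p-1>(d+1)(c-1)$, every monomial of $f^{p-1}$ is divisible by some $x_i^{cd}=x_i^{p+1}$, so this map is zero. Hence $X$ does not have stable forms of level $1$.

Thus Theorem \ref{thm:forms} with $t=1$ fails at every prime $p\equiv-1\pmod d$ below $d(d-2)$. This is an obstruction to our argument only, and not a counterexample to the conjecture.
\end{ex}

\section{Dimensions of Fano Schemes}\label{sec:dim}
\subsection{The Dimension Theorem}
We keep the notation of \S\ref{sec:setup}, but now allow characteristic zero. In that case, all lower bounds on $p$ are regarded as satisfied, and $\lfloor\rho/p\rfloor$ is read as zero.

Let $\bF_k(X/Z)\subset Z\times\Gr(k+1,n+1)$ be the scheme of $k$-planes contained in fibers of $X\to Z$. For $k=1$, it is the zero locus of a section of $\bigoplus_i\Sym^{d_i}\mathcal{S}^*$, where $\mathcal{S}$ is the tautological subbundle. Each of its components thus has dimension at least
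\[
\phi=b+2(n-1)-\sum_{i=1}^r(d_i+1)=m+\iota-3.
\]

\begin{thm}\label{thm:main}
Let $X$ satisfy \eqref{eqn:dagger}, and assume that $p>b+n$. Let $B\subset\bF_1(X/Z)$ be a family of lines sweeping out a subvariety of codimension $e$ in $X$. Then
\[
\dim B\leq\max\{\phi-e,\ m-2+\lfloor\rho/p\rfloor\}.
\]
If $Z$ is a point, $\phi-e$ may be replaced by $\phi-2e$. In particular, if $\iota\geq 1$ and $p\iota>\rho$, then every component of $\bF_1(X/Z)$ has dimension $\phi$.
\end{thm}
\begin{proof}
In characteristic $p$, take $t=\lfloor\rho/p\rfloor+1$. By Theorem \ref{thm:forms}, the subvariety $Y$ swept out by $B$ has stable forms of level $T(t,e)$. Theorem \ref{thm:lines} gives
\[
\dim B\leq m-e+T(t,e)-3,
\]
which is the stated bound. If $p\iota>\rho$, then $t\leq\iota$, and the bound is at most $\phi$.

In characteristic zero, spread out $Z$, $X$, $B$, and $Y$ over a finitely generated subring of $\KK$. After localizing this ring, we may assume that in every geometric fiber the hypotheses of \S\ref{sec:setup} hold, $B$ and $Y$ are integral of the original dimensions, and $B$ sweeps out $Y$. We then apply the above to a fiber of characteristic larger than $b+n$ and $\rho$.
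\end{proof}

The statement is local on $Z$, so it holds equally for smooth complete intersections in a projective bundle over any smooth variety.

\begin{cor}\label{cor:planes}
Let $X$ satisfy \eqref{eqn:dagger} with $\iota\leq1$, and assume that $p>\max\{b+n,\rho\}$. Then for all $k\geq 1$, every component of $\bF_k(X/Z)$ has dimension at most $(k+1)(m/2-k)$.
\end{cor}
\begin{proof}
By counting spanning $(j+1)$-tuples of points, a family of $j$-planes in an algebraic set of dimension $a$ has dimension at most $(j+1)(a-j)$. Consider a component of dimension $D$ whose planes sweep out a variety $Y$ of dimension $y$. If $y\leq m/2$, this count proves the claim.

Otherwise, let $B$ be the family of all lines contained in these planes. Theorem \ref{thm:main} gives $\dim B\leq m-2$. The lines of $B$ through a general point of $Y$ thus form a subset of $\PP^{n-1}$ of dimension at most $m-1-y$. The $k$-planes through that point give a family of $(k-1)$-planes in this subset, of dimension $D+k-y$. Hence $D+k-y\leq k(m-y-k)$, that is,
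\[
D\leq(k+1)(m/2-k)-(k-1)(y-m/2).\qedhere
\]
\end{proof}

\subsection{Projective Space}
In projective space, hyperplane sections make the bound on $p$ independent of $n$, and allow some singularities. We use the convention $\dim\emptyset=-1$.

\begin{cor}\label{cor:ci}
Let $X\subset\PP^n$ be a complete intersection of degrees $d_1,\ldots,d_r\geq2$. Let $c\geq0$ be an integer such that
\[
p>d+c\qquad\text{and}\qquad(c+1)p>(d+c-r-1)\delta+d.
\]
If $n\geq d+c$ and $\dim\Sing X\leq n-d-c-1$, then every component of $\bF_1(X)$ has dimension $\phi=2n-2-d-r$. In particular, this holds for every smooth Fano complete intersection when $p>(d-r-1)\delta+d$.
\end{cor}
\begin{proof}
We induct on $n$. If $n=d+c$, then $X$ is smooth and $\iota=c+1$. The two inequalities read $p>n$ and $p\iota>\rho$, so Theorem \ref{thm:main} applies.

Suppose that $n>d+c$ and that $B$ is a component of dimension at least $\phi+1=m+\iota-2$. Since $\iota\geq2$, we have $\dim B\geq m$. Let $H$ be a general hyperplane. By Bertini's theorem, $X\cap H\subset H$ again satisfies the hypotheses. By \eqref{eqn:hyperplane}, some line of $B$ lies in $H$. Containment in $H$ is given by two local equations, so $\dim\bF_1(X\cap H)\geq\phi-1$. But by induction this dimension is $\phi-2$, a contradiction. The last claim is the case $c=0$.
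\end{proof}

\begin{cor}\label{cor:hyp}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $d\geq2$, with $n\geq3$.
\begin{enumerate}
\item\label{h1} Assume that $p>d(d-1)$. If $d\leq n$, then $\bF_1(X)$ is a local complete intersection of pure dimension $2n-d-3$. If $d\geq n$, then $\dim\bF_1(X)\leq n-3$.
\item\label{h2} If $p\geq2d-1$ and $n\geq d+\lfloor d(d-2)/(p-d)\rfloor$, then $\bF_1(X)$ has pure dimension $2n-d-3$.
\item\label{h3} If $p>d(n-1)$, then any family of lines on $X$ sweeping out a variety of dimension $y$ has dimension at most $\max\{2y-d-1,\ n-3\}$.
\end{enumerate}
\end{cor}
\begin{proof}
Here $m=n-1$ and $\rho=d(n-1)$. Claim \ref{h3} is Theorem \ref{thm:main} for $Z$ a point, and it implies the part of claim \ref{h1} with $d\geq n$.

For $d\leq n$, the scheme $\bF_1(X)$ is non-empty by \cite[Th\'eor\`eme 2.1]{DM}. The rest of claim \ref{h1} follows from Corollary \ref{cor:ci} with $c=0$, since a zero locus of the expected dimension in a smooth variety is a local complete intersection.

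For claim \ref{h2}, take $c=\lfloor d(d-2)/(p-d)\rfloor$. Since $p-d\geq d-1$, we have $c\leq d-2$, so $p>d+c$. Moreover $(c+1)(p-d)>d(d-2)$, which is the second inequality of Corollary \ref{cor:ci}.
\end{proof}

In characteristic zero, claims \ref{h1} and \ref{h3} recover the main theorems of \cite{Yu}. As observed there, claim \ref{h3} implies Debarre's covering conjecture \cite[Conjecture 2]{Deb}: if $d\geq n-2$, every family of lines of dimension at least $n-2$ sweeps out $X$. This conjecture therefore holds for $p>d(n-1)$.

\begin{ex}[Fermat hypersurfaces]\label{ex:fermat}
Let $X\subset\PP^n$ be cut out by $\sum x_i^d$, with $d\geq n\geq 3$ and $p\nmid d$. If $\zeta^d=-1$, the section of $X$ by the hyperplane $x_1=\zeta x_0$ is a cone over a hypersurface in $\PP^{n-2}$. Its rulings form a family of dimension $n-3$, so the second bound in Corollary \ref{cor:hyp}(\ref{h1}) is attained.

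Now let $d=p+1$ and $p>n$. The restriction of $\sum x_i^{p+1}$ to a line with coordinates $u,v$ involves only the four monomials $u^{p+1},u^pv,uv^p,v^{p+1}$. Hence $\dim\bF_1(X)\geq2n-6$. On the other hand, $\lfloor\rho/p\rfloor=n-1$, and Theorem \ref{thm:main} gives $2n-4$.
\end{ex}

\subsection{Toric Varieties}
We adopt the notation of \cite{IK}. Let $Y_\A$ be a nonsingular projective toric variety and $\pi:\tau\to\Delta_\ell$ a maximal Cayley structure. By \cite[\S4]{IK}, the corresponding component of $\bF_k(Y_\A)$ is a Grassmann bundle $\Gr(k+1,\E)$, where $\E$ is a bundle of rank $\ell+1$ on a nonsingular toric variety $Z_\pi$.

The evaluation map $\PP(\E)\to Y_\tau$ is an isomorphism. Indeed, consider a $\pi$-face $\{v_0,\ldots,v_\ell\}$ with $\pi(v_j)=e_j$. By \cite[\S4]{IK}, the semigroup $\Gamma$ generated by $\pi^{-1}(e_j)-v_j$ is independent of $j$, and $\spec\KK[\Gamma]$ is the corresponding chart of $Z_\pi$. The semigroup generated by $\tau-v_j$ is then the direct sum of $\Gamma$ and the free semigroup on the $v_i-v_j$ for $i\neq j$. The evaluation map is therefore an open immersion over each chart. As it is also proper, it is an isomorphism.

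This description involves only the combinatorics of $\A$, so $Y_\tau\to Z_\pi$ is a $\PP^\ell$-bundle in every characteristic. For $X\subset Y_\A$, let $V_{\pi,k}$ be the scheme of $k$-planes of $X$ lying in its fibers. In characteristic zero, this is the scheme denoted $V_{\pi,k}$ in \cite{IK}.

\begin{cor}\label{cor:toric}
Let $X\subset Y_\A$ be cut out by $r$ divisors with restriction degrees $\delta_1,\ldots,\delta_r\geq0$ on the fibers of $Y_\tau\to Z_\pi$. Assume that $X\cap Y_\tau$ is smooth of pure dimension $m=\dim\tau-r\geq 1$, and that
\[
p>\max\Big\{\dim\tau,\ (m-1)\max_i\delta_i+\sum_i\delta_i\Big\}.
\]
Let $\phi=\dim\tau+\ell-2-\sum_i(\delta_i+1)$ be the expected dimension of \cite[\S2.3]{IK}. Then
\[
\dim V_{\pi,1}\leq\max\{\phi,\ m-2\}.
\]
If $\sum_i\delta_i\leq\ell$, then every component of $V_{\pi,1}$ has dimension $\phi$, and the class of $V_{\pi,1}$ in the Chow ring of $\Gr(2,\E)$ is $\prod_ic_{\delta_i+1}(\Sym^{\delta_i}\mathcal{S}^*\otimes\N_i)$. Here $\N_i$ is the line bundle on $Z_\pi$ for which the $i$th divisor restricts to the class of $\CO_{\PP(\E)}(\delta_i)\otimes\N_i$.
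\end{cor}
\begin{proof}
Over each chart of $Z_\pi$ that it meets, $X\cap Y_\tau$ satisfies \eqref{eqn:dagger} with $n=\ell$ and $d_i=\delta_i$. The dimension statements follow from Theorem \ref{thm:main}. The scheme $V_{\pi,1}$ is the zero locus of a section of $\bigoplus_i\Sym^{\delta_i}\mathcal{S}^*\otimes\N_i$. When it has the expected dimension, its class is the top Chern class of this bundle.
\end{proof}

We end with an example showing that the hypothesis $\sum_i\delta_i\leq\ell$ cannot be dropped.

\begin{ex}[Products of projective spaces]
Let $X\subset\PP^{n_1}\times\cdots\times\PP^{n_s}$ be any smooth Fano complete intersection of ample divisors whose multidegrees sum to at most $(n_1,\ldots,n_s)$. The maximal Cayley structures correspond to the $s$ factors, and Corollary \ref{cor:toric} applies to each. So in characteristic zero, or for $p$ above the stated bounds, each of the $s$ classes of lines on $X$ moves in the expected dimension.

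By contrast, consider the Calabi--Yau threefolds of bidegree $(3,3)$ in $\PP^2\times\PP^2$. Here $\phi=0$, and in characteristic zero a general one contains finitely many lines \cite{IK}. Assume that $p>9$. For general cubics $g_0,g_1,g_2$ in the coordinates of the second factor, the threefold
\[
g_0x_0^3+g_1x_1^3+g_2x_2^3=0
\]
is smooth by the Jacobian criterion. Its fibers over the curve $g_0=0$ are unions of lines. It therefore contains a one-dimensional family of lines, attaining the bound $m-2=1$ of Corollary \ref{cor:toric}.
\end{ex}

\end{document}
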